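\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\E}{\operatorname{E}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\fpr}{\operatorname{fpr}}

\title{The Probability of Generating a Classical Group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a finite linear, unitary, symplectic or orthogonal group of dimension $n$. We show, without the Classification of Finite Simple Groups, that the proportion of elements of $G$ lying in a proper irreducible subgroup tends to $0$ as $n\to\infty$, uniformly in the field. (Orthogonal subgroups of symplectic groups in characteristic $2$ are a necessary exception.) This statement answers a question of Cameron and Kantor, and the proofs of Shalev (1998) and Fulman and Guralnick (2018) depend on the Classification. As a consequence we obtain a classification-free proof of Dixon's conjecture for all classical groups of large dimension. The main tool is a linear analogue of Jordan's theorem on primitive groups containing a $p$-cycle, which we prove using Kloosterman sums.
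\end{abstract}

\maketitle

\section{Introduction}

Let $V$ be a vector space of dimension $n$ over the field $\F$ with $q$ elements, and let $G$ be one of $\SL(V)$, $\operatorname{SU}(V)$, $\operatorname{Sp}(V)$, $\Omega(V)$. We study the probability
\[
p(G):=\frac{\#\{(x,y)\in G\times G:\ \langle x,y\rangle=G\}}{|G|^2}.
\]

Dixon \cite{Di} proved that two random elements generate $A_n$ with probability tending to $1$, and conjectured the same for all finite simple groups. Kantor and Lubotzky \cite{KL} proved this for the classical groups, and Liebeck and Shalev \cite{LS} completed the remaining cases. For permutations, {\L}uczak and Pyber \cite{LuP} found a much stronger statement: a \emph{single} random permutation is unlikely to lie in any transitive group other than $A_n$ and $S_n$. Cameron and Kantor \cite{CK} asked for the analogous statement about matrices. It was proved by Shalev \cite{Sh} for linear groups over a fixed field, and by Fulman and Guralnick \cite{FG} for all classical groups.

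The theorems of Dixon and of {\L}uczak and Pyber are elementary. By contrast, all the results on matrix groups just mentioned rely on the Classification of Finite Simple Groups (CFSG), which is used to control the unknown almost simple subgroups. Eberhard and Virchow \cite{EV1} removed CFSG from Babai's estimate \cite{Ba} for the rate of convergence in Dixon's theorem, and then gave a CFSG-free proof that $p(\SL(V))\to1$ \cite{EV2}. In bounded dimension the theorem of Larsen and Pink \cite{LaP} describes the subgroups without CFSG, but its constants depend on the dimension. Here we treat unbounded dimension, for all classical types and in the strong one-element form.

Let $\X$ be the set of proper nonzero subspaces of $V$ if $G=\SL(V)$, and otherwise the set of those that are nondegenerate or totally singular. If $q$ is even we add to $\X$ the nonsingular $1$-spaces in the orthogonal case, and the quadratic forms polarizing to the given form in the symplectic case. Apart from this last addition, a subgroup has no fixed point on $\X$ exactly when it is irreducible. Put
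\[
P_1(G):=\frac{\#\{x\in G:\ x\in H\text{ for some }H\lneq G\text{ with no fixed point on }\X\}}{|G|}.
\]
We prove the following without CFSG.

\begin{thm}\label{one}
We have $P_1(G)\to0$ as $n\to\infty$, uniformly in $q$ and in the type of $G$.
\end{thm}

\begin{thm}\label{two}
We have $p(G)\to1$ as $n\to\infty$, uniformly in $q$ and in the type of $G$. Moreover, uniformly in $g\in G$, the probability that $\langle g,x\rangle\neq G$ for a random $x\in G$ is at most
\[
\sum_{\mathcal O}\fpr(g,\mathcal O)+o(1),
\]
where $\mathcal O$ runs over the orbits of $G$ on $\X$ and $\fpr(g,\mathcal O)$ is the proportion of points of $\mathcal O$ fixed by $g$.
\end{thm}

These statements are known with CFSG, and we claim no rate of convergence. What is new is their independence of CFSG. To our knowledge this was not known for Theorem~\ref{one} in any type, nor for the first part of Theorem~\ref{two} in the unitary, symplectic and orthogonal types.

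In the elementary proofs for permutations, unknown primitive groups are excluded by criteria such as Jordan's: a primitive group containing a $p$-cycle, with $p\leq n-3$ prime, contains $A_n$. There are CFSG-free criteria for linear groups containing a long root element \cite{Ka1} or a Singer cycle \cite{Ka2}, but it is not true that almost every matrix has a power of either kind. Criteria based on primitive prime divisors \cite{GPPS} apply much more widely, but use CFSG. Our main task is to find a criterion with both advantages.

Call $t\in\GL(V)$ a \emph{stingray element of dimension $e$} if $V=\im(t-1)\oplus\ker(t-1)$ and $t$ acts irreducibly on $\im(t-1)$, which has dimension $e\geq1$. A \emph{split torus of dimension $k$} is a Singer subgroup of $\GL(U)$, where $U$ is a $k$-dimensional subspace (totally singular if there is a form) and $\GL(U)$ is embedded in the isometry group as in Definition~\ref{block}. An irreducible group is \emph{quasiprimitive} if $V$ is a homogeneous module for each of its normal subgroups. Primitive groups are quasiprimitive.

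\begin{thm}\label{jordan}
Let $H$ be a quasiprimitive group of isometries of $V$. Suppose that $H$ contains
\begin{enumerate}
\item a stingray element $t$ of dimension $e$, and
\item a subgroup $T$ of order at least $q^{0.9k}$ of a split torus of prime dimension $k\geq400e^2$.
\end{enumerate}
Then either $H\geq G$, or $V$ is symplectic, $q$ is even, and $H$ preserves a quadratic form polarizing to the given form.
\end{thm}

Here is a sketch of the argument. The way in which several conjugates of $t$ multiply is governed by the inner products between their supports. Weil's bound for Kloosterman sums lets us prescribe these inner products when the conjugating elements come from $T$. Suitable choices give a unipotent element, then commutators of smaller and smaller rank, and finally a natural copy of $\SL_5(q)$, from which we recover $G$. Recording conjugates by a Gram matrix and lowering the rank by a commutator is also the method of Jezernik and Mi\v s\v ci\v c \cite{JM}, who assume that the group is $\SL(V)$ and bound its diameter.

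To deduce Theorem~\ref{one} we show by the second moment method that a random element has powers as in (1) and (2). This follows Dixon's use of cycles of prime length. Imprimitive groups are excluded by an adaptation of Erd\H os's multiplication table argument (see \cite{EFG} for its role in the theory of permutations).

\section{Some tori and character sums}

We use standard facts about classical groups, including Witt's theorem, from \cite{Ta}. Let $I$ be the full isometry group of $V$, with $I=\GL(V)$ in the linear case. In the other cases $V$ carries a nondegenerate form $(\,,)$, linear in the first variable, with $(v,u)=\epsilon\overline{(u,v)}$ and $\epsilon=\pm1$. The bar is trivial except in the unitary case, where $q$ is a square. We omit the orthogonal groups of odd dimension in characteristic $2$, since they are isomorphic to symplectic groups. The adjoint of an endomorphism $\nu$ is $\nu^*$, so $\ker\nu=(\im\nu^*)^\perp$.

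We have $|I:G|\leq2q$, and $|I:G|\leq4$ in the symplectic and orthogonal cases. If $Z$ is a nondegenerate subspace of large dimension (a direct summand in the linear case), the corresponding groups on $Z$ satisfy $I(Z)G=I$ and $I(Z)\cap G=G(Z)$.

\begin{defn}\label{block}
A \emph{split block of dimension $k$} is a decomposition $V=R\oplus Z$ in the linear case, and otherwise a decomposition $V=(R\oplus R')\perp Z$ with $R,R'$ totally singular. In both cases $\dim R=k$. Its group is $L=\GL(R)$, acting dually on $R'$ and trivially on $Z$.

If there is a form, a \emph{nonsplit block of dimension $k$} is a decomposition $V=R\perp Z$ with $\dim R=k$, where $k$ is odd in the unitary case, $k$ is even in the other cases, and $R$ has minus type in the orthogonal case. Its group is $L=I(R)$.

We put $\tau=q^k-1$ for a split block and $\tau=q^{k/2}+1$ for a nonsplit block.
\end{defn}

The spaces $R$ in the nonsplit case are the only nondegenerate spaces of dimension at least $3$ that admit an irreducible isometry.

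\begin{lem}\label{singer}
Let $k\geq3$. Each element of $L$ that is irreducible on $R$ lies in exactly one Singer subgroup of $L$. These subgroups are conjugate, cyclic of order $\tau$, and of index $k$ in their normalizers. If $k$ is large, an element of a Singer subgroup whose order exceeds $\tau^{2/3}$ is irreducible on $R$, and has no eigenvalue common to $R$ and $R'$.
\end{lem}

\begin{proof}
For the first two assertions see \cite{Hu}. Regard the element as $\lambda\in\F_{q^k}$. An element of a finite field $\mathbb E$ that is inverted by a field automorphism has order at most $|\mathbb E|^{1/2}+1$. If $\lambda$ is reducible it lies in a field of order at most $q^{k/2}$. Its order is then at most $q^{k/2}$ in the split case, and at most $q^{k/4}+1$ in the nonsplit case, where $\lambda^{q^{k/2}}=\lambda^{-1}$. If $R$ and $R'$ share an eigenvalue then $\lambda$ is inverted by an automorphism of $\F_{q^k}$, and has order at most $q^{k/2}+1$.
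\end{proof}

Let $\K=\F_{q^k}$ and let $\Tr\colon\K\to\F$ be the trace. We need Weil's bound for twisted Kloosterman sums.

\begin{lem}\label{weil}
Let $\omega$ be a nontrivial additive character and $\chi$ any multiplicative character of $\K$. If $a,b\in\K$ are not both zero then
\[
\Bigl|\sum_{\lambda\in\K^\times}\chi(\lambda)\,\omega(a\lambda+b\lambda^{-1})\Bigr|\leq2q^{k/2}.
\]
\end{lem}

\begin{proof}
If $ab=0$ this is a Gauss sum. Otherwise see \cite{We} or \cite[Theorem 4.1.1]{Kat}.
\end{proof}

\begin{lem}\label{choice}
Let $k\geq20$ and let $T\leq\K^\times$ have order at least $q^{0.9k}$. Let $S$ be an $\F$-subspace of $\K$ with $\dim S\leq k/10$, and let $\phi,\psi\colon S\to\F$ be linear. Then there is $\lambda\in T$ such that
\[
\Tr(\lambda s)=\phi(s),\qquad\Tr(\lambda^{-1}s)=\psi(s)\qquad(s\in S),
\]
and the sum $\lambda^{-1}S+S+\lambda S$ is direct.
\end{lem}

\begin{proof}
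Averaging Lemma~\ref{weil} over the characters $\chi$ trivial on $T$ gives the same bound for $\sum_{\lambda\in T}\omega(a\lambda+b\lambda^{-1})$. By Fourier inversion on $S\times S$, the displayed equations therefore have at least
\[
|T|/|S|^2-2q^{k/2}\geq q^{0.7k}-2q^{0.5k}>2q^{0.3k}
\]
solutions in $T$. If the sum is not direct, then $\lambda$ is a root of a nonzero polynomial of degree at most $2$ with coefficients in $S$. There are at most $2|S|^3\leq2q^{0.3k}$ such roots.
\end{proof}

\section{A linear Jordan theorem}

In this section we prove Theorem~\ref{jordan}. Write the split block of $T$ as $V=U\oplus Z$ or $V=(U\oplus U')\perp Z$. Identify $U$ with $\K$ so that $T\leq\K^\times$ acts by multiplication, and let $\alpha\colon V\to U=\K$ be the projection along the other summands.

Quasiprimitivity will be used only through the following remark. If a subgroup of $H$ has a composition factor of multiplicity one on $V$, then its normal closure in $H$, being homogeneous, is irreducible. This applies to $\langle t\rangle$.

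\begin{lem}\label{chain}
After replacing $t$ by an $H$-conjugate, we may assume that
\[
\alpha(Ct^jU)\neq0\quad\text{for some }j,\qquad\text{where }C=t+t^{-1}-2.
\]
\end{lem}

\begin{proof}
For an $H$-conjugate $s$ of $t$, let $P_s$ be the projection onto $R_s=\im(s-1)$ along $\ker(s-1)$. Call a sequence $s_1,\dots,s_m$ of conjugates a \emph{chain} if $P_{s_1}U\neq0$ and $P_{s_{i+1}}R_{s_i}\neq0$ for all $i<m$. The normal closure of $t$ is irreducible, so it does not fix $U$ pointwise, and chains exist. The sum of the spaces $R_{s_m}$ over all chains is invariant under every conjugate of $t$, so it is $V$. Hence there is a chain with $\alpha(R_{s_m})\neq0$. Choose one with $m$ minimal.

Suppose $m\geq2$. Then $P_{s_2}U=0$. The spaces $(g-1)U$ with $g\in\langle s_1\rangle$ span the irreducible module $R_{s_1}$, so $P_{s_2}gU\neq0$ for some such $g$. Thus $s=g^{-1}s_2g$ satisfies $P_sU\neq0$. Let $\pi=P_{s_3}$ if $m\geq3$ and $\pi=\alpha$ if $m=2$. By minimality $\pi R_{s_1}=0$, so $\pi R_s=\pi g^{-1}R_{s_2}=\pi R_{s_2}\neq0$. The chain $s,s_3,\dots,s_m$ contradicts minimality.

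So $m=1$, and we take $t=s_1$. The map $C=t^{-1}(t-1)^2$ is invertible on $R_t$ and zero on $\ker(t-1)$. Hence the spaces $Ct^jU$ span $R_t$, on which $\alpha$ is nonzero.
\end{proof}

To treat all types together, put $\tilde V=V$ if there is a form. In the linear case put $\tilde V=V\oplus V^*$ with its natural alternating form, and let $U'\leq V^*$ be the annihilator of $Z$. In all cases $H$ acts on $\tilde V$ by isometries, and $T$ acts trivially on $M^\perp$, where $M=U\oplus U'$. We extend $\alpha$ to be zero on $U'\oplus M^\perp$.

Define a semilinear map $\beta\colon\tilde V\to\K$ by $(z,v)=\Tr(z\beta(v))$ for all $z\in U$. For $\lambda\in T$ we have $\alpha(\lambda v)=\lambda\alpha(v)$ and $\beta(\lambda v)=\lambda^{-1}\beta(v)$, and
\begin{equation}\label{gram}
(\lambda u,v)=\Tr\bigl(\lambda\,\alpha(u)\beta(v)\bigr)+\epsilon\,\overline{\Tr\bigl(\lambda^{-1}\alpha(v)\beta(u)\bigr)}+(u_0,v_0),
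\end{equation}
where $u_0,v_0$ are the components of $u,v$ in $M^\perp$. For subspaces $A,B\leq\tilde V$, let $A\cdot B\leq\K$ be the $\F$-span of the products $\alpha(a)\beta(b)$ with $a\in A$, $b\in B$. Note that $A\cdot B$ and $B\cdot A$ may differ.

\begin{defn}
Let $\nu$ be an endomorphism of $\tilde V$, and put $A=\im\nu$ and $B=\im\nu^*$. We call $\nu$ \emph{admissible} if
\begin{enumerate}
\item[(a)] $1+\nu-\nu^*\in H$;
\item[(b)] $A+B$ is a totally isotropic subspace of $M$;
\item[(c)] $\alpha(\nu U)\neq0$, or equivalently $(\nu U,U')\neq0$;
\item[(d)] $A\cdot B\cap(A\cdot A+B\cdot B+B\cdot A)=0$.
\end{enumerate}
\end{defn}

We shall twice use the fact that if all products of three factors from $\{m,m'\}$ vanish, then
\begin{equation}\label{comm}
(1+m)(1+m')(1+m)^{-1}(1+m')^{-1}=1+mm'-m'm.
\end{equation}

\begin{lem}\label{exists}
There is an admissible endomorphism of rank at most $2e$.
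\end{lem}

\begin{proof}
Let $\theta=t-1$, acting on $\tilde V$. Its image $R$ is nondegenerate of dimension at most $2e$. Let $P=P^*$ be the orthogonal projection onto $R$, and put $S_0=R\cdot R$. Then $\dim S_0\leq4e^2$, and $S_0\neq0$ by Lemma~\ref{chain}.

By Lemma~\ref{choice}, choose $\lambda_1\in T$ such that $\Tr(\lambda_1^{\pm1}s)=\Tr(s)$ on $S_0$ and the sum $S_1=\lambda_1^{-1}S_0+S_0+\lambda_1S_0$ is direct. Then choose $\lambda_2\in T$ in the same way with $S_1$ in place of $S_0$. By directness $\lambda_1,\lambda_2\neq1$. With $\lambda_0=1$, formula \eqref{gram} gives
\[
P\lambda_i^{-1}\lambda_lP=P\qquad(0\leq i,l\leq2).
\]
Therefore the maps $D_i=(\lambda_i-1)P$ satisfy
\begin{equation}\label{DD}
PD_i=0,\qquad D_i^*P=0,\qquad D_i^*D_l=0\qquad(i,l\in\{1,2\}).
\end{equation}
Since $\lambda_it\lambda_i^{-1}=1+(P+D_i)\theta(P+D_i^*)$, the elements $1+m=t^{-1}\lambda_1t\lambda_1^{-1}$ and $1+m'=t^j(t^{-1}\lambda_2t\lambda_2^{-1})t^{-j}$ of $H$ are given by
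\begin{align*}
m&=D_1\theta+t^{-1}\theta D_1^*+D_1\theta D_1^*,\\
m'&=D_2\theta t^{-j}+t^{j-1}\theta D_2^*+D_2\theta D_2^*.
\end{align*}
Here $j$ is as in Lemma~\ref{chain}. By \eqref{DD} all triple products vanish, and since $C=C^*$ we have
\[
mm'=\nu:=D_1Ct^jD_2^*,\qquad m'm=D_2Ct^{-j}D_1^*=\nu^*.
\]
So (a) follows from \eqref{comm}. We have $A\leq(\lambda_1-1)R$ and $B\leq(\lambda_2-1)R$, which gives the bound on the rank and, with \eqref{DD}, condition (b). Condition (c) holds because $\alpha(\nu U)=(\lambda_1-1)\alpha(Ct^jU)$.

An element of the intersection in (d) has the form
\[
(\lambda_1-1)(\lambda_2^{-1}-1)s=s_1+(\lambda_2-1)(\lambda_2^{-1}-1)s'+(\lambda_2-1)s_1'
\]
with $s,s'\in S_0$ and $s_1,s_1'\in S_1$. Comparing components in $\lambda_2^{-1}S_1$ gives $(\lambda_1-1)s=-s'$. Since $\lambda_1S_0\cap S_0=0$, we get $s=0$.
\end{proof}

\begin{lem}\label{rankone}
There is an admissible endomorphism of rank $1$.
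\end{lem}

\begin{proof}
Let $\nu$ be admissible of rank $r$, with $2\leq r\leq2e$. It suffices to find one of smaller rank. Put $S=(A+B)\cdot(A+B)$, so that $\dim S\leq16e^2$. Let $\phi$ be a linear functional on $A\cdot B$, to be chosen below. By (d) we can extend $\phi$ to $S$ so that it vanishes on $A\cdot A+B\cdot B+B\cdot A$. Take $\lambda$ from Lemma~\ref{choice} with this $\phi$ and with $\psi=0$. By (b) and \eqref{gram},
\[
\lambda A\perp A,\qquad\lambda B\perp A+B,\qquad(\lambda a,b)=\phi\bigl(\alpha(a)\beta(b)\bigr)\quad(a\in A,\ b\in B).
\]
Let $\mu=\lambda\nu\lambda^{-1}$. All products of two factors from $\{\nu,\nu^*,\mu,\mu^*\}$ vanish, except possibly $\nu\mu$ and $\mu^*\nu^*$. Applying \eqref{comm} to $\nu-\nu^*$ and $\mu-\mu^*$ shows that $\nu'=\nu\mu$ satisfies (a). The images of $\nu'$ and its adjoint satisfy $A'\leq A$ and $B'\leq\lambda B$, so (b) holds. Condition (d) holds because $A'\cdot B'\leq\lambda^{-1}S$, while the other three products lie in $S+\lambda S$.

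The rank of $\nu'$ is the rank of the pairing $(a,b)\mapsto\phi(\alpha(a)\beta(b))$ on $A\times B$. Moreover
\begin{equation}\label{c}
(\nu'\lambda u,u')=\phi\bigl(\alpha(\nu u)\beta(\nu^*u')\bigr)\qquad(u\in U,\ u'\in U').
\end{equation}
We must choose $\phi$ so that the pairing is degenerate and \eqref{c} is not identically zero.

Suppose first that $\alpha|_A$ or $\beta|_B$ is not injective. Then the pairing is degenerate for every $\phi$. By (c) there are $u,u'$ with $(\nu u,u')=(u,\nu^*u')\neq0$. Then $\alpha(\nu u)\beta(\nu^*u')\neq0$, and we choose $\phi$ nonzero on this element.

Now suppose that both maps are injective. Then $U+B^\perp=U'+A^\perp=\tilde V$, so $\nu U=A$ and $\nu^*U'=B$. Hence \eqref{c} is not identically zero as long as $\phi\neq0$. Take independent $b_1,b_2\in B$. The ratio $\beta(b_2)/\beta(b_1)$ is not in $\F$, so it generates $\K$ over $\F$, because $k$ is prime. It therefore cannot preserve the proper nonzero subspace $\alpha(A)$ of $\K$. Thus $\alpha(A)\beta(b_1)\neq A\cdot B$, and we choose $\phi\neq0$ vanishing on $\alpha(A)\beta(b_1)$.
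\end{proof}

\begin{lem}\label{sl5}
There is a decomposition $\tilde V=(W\oplus W')\perp Z_0$, with $W,W'$ totally isotropic of dimension $5$, such that $H$ contains $\SL(W)$, acting dually on $W'$ and trivially on $Z_0$.
\end{lem}

\begin{proof}
Let $\nu(v)=(v,b)a$ be admissible. By (c) and (d), $s_0=\alpha(a)\beta(b)$ does not lie in $S'=A\cdot A+B\cdot B+B\cdot A$. Put $S=\F s_0\oplus S'$. Let $\xi$ generate $\F^\times$, and let $(c_{ij})$ be the $5\times5$ matrix with $c_{i+1,i}=1$ for $i\leq4$, $c_{1,5}=\xi$, and all other entries zero.

We choose $\lambda_1=1,\lambda_2,\dots,\lambda_5\in T$ in turn so that
\[
\Tr(\lambda_i\lambda_j^{-1}s_0)=c_{ij},\qquad\Tr(\lambda_i\lambda_j^{-1}S')=0\qquad(i\neq j),
\]
and so that each of the sums $\sum_j\lambda_jS$ and $\sum_j\lambda_j^{-1}S$ is direct. To choose $\lambda_i$, apply Lemma~\ref{choice} to the space $\sum_{j<i}(\lambda_jS+\lambda_j^{-1}S)$, which contains $S$ and has dimension at most $32$. Directness at the previous step makes the prescribed values consistent, and the lemma provides directness at the next.

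Put $a_i=\lambda_ia$ and $b_i=\lambda_ib$. By (b) and \eqref{gram} we have $(a_i,a_j)=(b_i,b_j)=0$ and $(a_i,b_j)=c_{ij}$ for all $i,j$. Since $(c_{ij})$ is invertible, the $a_i$ and the $b_i$ are bases of totally isotropic spaces $W$ and $W'$ in duality. The five elements $\lambda_i(1+\nu-\nu^*)\lambda_i^{-1}$ of $H$ preserve $W$ and $W'$ and act trivially on $Z_0=(W+W')^\perp$. On $W$ they are the elementary matrices
\[
e_{12}(1),\quad e_{23}(1),\quad e_{34}(1),\quad e_{45}(1),\quad e_{51}(\xi).
\]
The relations $[e_{ij}(c),e_{jl}(c')]=e_{il}(cc')$ give $e_{ij}(\xi)$ for all distinct $i,j\leq4$, then $e_{ij}(\xi^m)$ for all $m\geq1$, and then all elementary matrices.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{jordan}]
The $\SL(W)$-modules $W$ and $W'$ are not isomorphic. In the linear case it follows that one lies in $V$ and the other in $V^*$, and we may assume $W\leq V$. In every case $W$ has multiplicity one in $V$, so the normal closure $N$ of $\SL(W)$ in $H$ is irreducible on $V$. The group $N$ is generated by elements $g$ for which $g-1$ has rank at most $2$ on $\tilde V$. For any such $g$ and any $v\in\tilde V$,
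\begin{equation}\label{room}
\dim\{a\in W:\ ga=a,\ (a,v)=0\}\geq2.
\end{equation}

For $0\neq a\in W$, let $Q_a$ be the group of isometries of the form $(\,,)$ that fix $a$ and act trivially on $a^\perp/\F a$. Each element of $Q_a$ acts on $a^\perp$ as $w\mapsto w+(w,v)a$, with $v\in a^\perp$ unique modulo $\F a$. This defines a homomorphism $\delta_a\colon Q_a\to a^\perp/\F a$. Let $\Delta(a)$ be the preimage in $a^\perp$ of $\delta_a(H\cap Q_a)$. It is an additive group, and
\[
\Delta(ha)=h\Delta(a)\quad(h\in H),\qquad\Delta(ca)=\bar c^{\,-1}\Delta(a)\quad(c\in\F^\times).
\]

The transvections of $\SL(W)$ show that $\Delta(a)\geq W'\cap a^\perp$. The stabilizer of $a$ in $\SL(W)$ is transitive on $W\setminus\F a$. So if $\Delta(a)$ contains a vector $w+z$ with $w\in W\setminus\F a$ and $z\in Z_0$, then, by taking differences, it contains $W$. Since $\SL(W)$ is transitive on $W\setminus0$, neither this alternative nor the group $X=\Delta(a)\cap Z_0$ depends on $a$. In particular $X$ is an $\F$-subspace. We conclude that
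\[
\Delta(a)=(Y\cap a^\perp)+\F a\qquad(0\neq a\in W),
\]
where $Y$ is one of the spaces $W'\oplus X$ and $W\oplus W'\oplus X$.

Let $v\in Y$, and let $g$ be one of the generators of $N$ above. For each nonzero $a$ in \eqref{room} we have $gv\in g\Delta(a)=\Delta(a)\leq Y+\F a$. Using two independent vectors $a$ gives $gv\in Y$. Thus $Y$ is $N$-invariant.

\emph{The linear case.} Here $N$ is irreducible on $V^*$ and $W'\leq Y$, so $V^*\leq Y$. Hence $H$ contains all transvections of $V$ with centre $\F a$. The same holds for every vector in $Ha$, and these span $V$. So $H\geq\SL(V)$.

\emph{The other cases.} Here $Y=V$, so $\delta_a$ maps $H\cap Q_a$ onto $a^\perp/\F a$. The vector $a$ is singular, because in characteristic $2$ an $\SL(W)$-invariant additive function on $W$ is zero. Thus $I\cap Q_a$ is the unipotent radical of the stabilizer of $\F a$ in $G$. If $H$ contains this radical, then it also contains an opposite one, since some vector in $Ha$ is not orthogonal to $a$. Two opposite unipotent radicals generate $G$, so in that event we are done.

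In the orthogonal case $\delta_a$ is injective on $I\cap Q_a$. In the unitary case, and in the symplectic case with $q$ odd, $\ker\delta_a$ is both the centre and the derived subgroup of $Q_a$. So in these cases $H\geq I\cap Q_a$.

There remains the symplectic case with $q$ even. Then $Q_a$ consists of the maps
\[
\rho(a,v,c)\colon w\mapsto w+(w,v)a+(w,a)v+c(w,a)a\qquad(v\in a^\perp,\ c\in\F),
\]
which satisfy $\rho(da,v,c)=\rho(a,dv,d^2c)$ and
\[
\rho(a,v,c)\rho(a,v',c')=\rho\bigl(a,v+v',c+c'+(v,v')\bigr).
\]
If $H$ contains $\rho(a,0,c)$ for some $c\neq0$, then conjugation by $\SL(W)$ gives every $c$, so $H\geq Q_a$ and we are done. Otherwise, for each $v\in a^\perp$ there is a unique $\kappa_a(v)\in\F$ with $\rho(a,v,\kappa_a(v))\in H$. For $h\in H$ and $d\in\F^\times$ we have
\[
\kappa_{ha}(hv)=\kappa_a(v),\quad\kappa_a(dv)=d^2\kappa_{da}(v),\quad\kappa_a(v+v')=\kappa_a(v)+\kappa_a(v')+(v,v').
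\]
Hence $\kappa_a|_{Z_0}$ is a quadratic form independent of $a\in W\setminus0$. The function $\kappa_a$ vanishes on $W'\cap a^\perp$, since $\rho(a,w',0)\in\SL(W)$ for $w'$ in that space. It vanishes on $W$, since it is additive there and constant on $W\setminus\F a$. So all these functions $\kappa_a$ are restrictions of the quadratic form
\[
\kappa(w+w'+z)=(w,w')+\kappa_a(z)\qquad(w\in W,\ w'\in W',\ z\in Z_0),
\]
which polarizes to $(\,,)$. For $g,v$ and $a\neq0$ as in \eqref{room} we get $\kappa(gv)=\kappa_{ga}(gv)=\kappa(v)$. Thus $N$ preserves $\kappa$. Two quadratic forms with the same polarization differ by the square of a linear form, so the irreducible group $N$ preserves only one of them. Since $H$ normalizes $N$, it preserves $\kappa$.
\end{proof}

\section{One element}

From now on $n\to\infty$, and all estimates are uniform in $q$ and the type. An element \emph{fixes} a decomposition if it preserves each summand.

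\begin{defn}
A block is \emph{good} for $x\in I$ if $x$ fixes it, $x$ acts on $R$ as an irreducible element of order at least $\tau^{0.95}$, and for each eigenvalue $\lambda$ of $x|_R$ and each $1\leq j\leq n$ the number $\lambda^j$ is a simple eigenvalue of $x^j$ on $V$. When counting good blocks we identify two that differ by interchanging $R$ and $R'$.
\end{defn}

We shall count good blocks in $G$ and also in two kinds of subgroup. A \emph{splitting} is a decomposition $V=V_1\oplus V_2$ with nonzero summands, such that, if there is a form, either $V_1\perp V_2$ or both summands are totally singular.

\begin{lem}\label{moments}
Let $J=I$, $d=n$ and $\gamma=1$, or let $J\leq I$ be the stabilizer of a splitting, $d=\min_i\dim V_i$ and $\gamma=2$. Consider either split blocks or, if $J=I$, nonsplit blocks. Let $K\subseteq[\log^3n,d/10]$ be a set of possible dimensions, and put
\[
\Lambda=c\sum_{k\in K}\frac1k,
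\]
where $c=1/2$ for split blocks in a space with a form, and $c=1$ otherwise. For uniformly random $x\in J\cap G$, the number $X$ of good blocks of the given kind with dimension in $K$ satisfies
\[
\E X=(\gamma+o(1))\Lambda,\qquad\Var X\leq\gamma\Lambda+o(\Lambda^2).
\]
\end{lem}

\begin{proof}
A good block is determined by the eigenvalues on $R$, since these are simple. For the same reason it is compatible with the splitting, if there is one, in the sense that each of its summands is the sum of its intersections with $V_1$ and $V_2$, and $R$ lies in one of them. If we distinguish $R$ from $R'$, the compatible blocks of dimension $k$ form $\gamma$ orbits under $J$. The factor $c$ accounts for this distinction.

The stabilizer of such a block in $J$ is $L\times J_Z$, where $J_Z$ acts only on $Z$ and maps onto $J/(J\cap G)$. Thus $J\cap G$ is transitive on each of the $\gamma$ orbits, and $x$ fixes on average one block in each. Given that $x$ fixes a particular block, $x|_R$ is uniform in $L$, and the law of $x$ has density at most $2q$ with respect to the uniform measure on $L\times J_Z$.

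By the divisor bound, a cyclic group of order $\tau$ has at most $\tau^{0.96}$ elements of order less than $\tau^{0.95}$. So by Lemma~\ref{singer}, $x|_R$ is irreducible of order at least $\tau^{0.95}$ with probability $(1-o(1))/k$. In this event $x^j|_R$ has order greater than $\tau^{2/3}$ for all $j\leq n$, because $k\geq\log^3n$. By Lemma~\ref{singer} again, the block is then good unless $\lambda^j=\zeta^j$ for some $j\leq n$ and some eigenvalue $\zeta$ of $x|_Z$. For fixed $x|_Z$ this excludes at most $n^3$ elements of each Singer subgroup, so it has probability at most $2qn^3/(k\tau)=o(1/k)$. This proves the formula for $\E X$, and shows also that $\E X\leq\gamma\Lambda$.

Two different good blocks have disjoint sets of eigenvalues, so the summands $R,R'$ of each lie in the summand $Z$ of the other. With $R$ and $R'$ distinguished, such ordered pairs of compatible blocks of dimensions $k,k'$ form at most $\gamma^2$ orbits under $J$. As before, $x$ fixes on average one pair in each orbit, and its action on a fixed pair is uniform in the product of the two groups. Both restrictions are irreducible with probability at most $1/(kk')$. Hence $\E X(X-1)\leq\gamma^2\Lambda^2$, and the bound on the variance follows.
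\end{proof}

\begin{lem}\label{degree}
Let $x$ be uniformly random in a coset of $G$ in $I$, and let $j\geq3$. The probability that the characteristic polynomial of $x$ has an irreducible factor of degree $j$ is $O(1/j)$.
\end{lem}

\begin{proof}
In this event $x$ acts irreducibly on some $j$-dimensional subspace $R$. If there is a form, $R$ is nondegenerate or totally singular. So $R$ belongs to one of at most three $I$-orbits. Its stabilizer in $I$ induces the full group $L=\GL(R)$ or $L=I(R)$. By Lemma~\ref{singer}, the elements of the stabilizer that are irreducible on $R$ are covered by the preimages $B$ of the $|L|/(j\tau)$ Singer subgroups. Each $B$ meets our coset in at most $|B\cap G|$ elements. Therefore the expected number of subspaces in the orbit on which $x$ acts irreducibly is at most $|I:BG|/j$. In the linear and unitary cases the determinant maps $B$ onto $I/G$, by surjectivity of the norm. In the other cases $|I:G|\leq4$.
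\end{proof}

\begin{lem}\label{powers}
For uniformly random $x\in G$, with probability $1-o(1)$ the group $\langle x\rangle$ satisfies hypotheses (1) and (2) of Theorem~\ref{jordan}.
\end{lem}

\begin{proof}
For a prime $\ell\geq\log^3n$, an \emph{$\ell$-block} will mean a split block of dimension $\ell$, or a nonsplit block of dimension $\ell$ in the unitary case and $2\ell$ in the other cases. The sum of $1/\ell$ over the primes in either of the intervals
\[
\bigl[\log^3n,\ \exp(\sqrt{\log n})\bigr],\qquad\bigl[\exp(3\sqrt{\log n}),\ n/10\bigr]
\]
tends to infinity. By Lemma~\ref{moments} and Chebyshev's inequality, with probability $1-o(1)$ there is a good $\ell$-block for some $\ell$ in each interval. We may require the second block to be split, and the first to be split in the linear case and nonsplit otherwise.

Given a fixed block and the action of $x$ on $R$, the restriction $x|_Z$ is uniform in a coset of $G(Z)$. By Lemma~\ref{degree}, its characteristic polynomial has an irreducible factor of degree divisible by $\ell$ with probability $O(\log n/\ell)$. So the expected number of good $\ell$-blocks in our ranges for which this happens is
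\[
O\Bigl(\sum_{\ell\geq\log^3n}\frac{\log n}{\ell^2}\Bigr)=o(1).
\]

Consider a good $\ell$-block for which it does not happen, and let $m$ be the order of $x|_Z$. The part of $m$ prime to $q$ divides $q^j-1$ for some $j$ prime to $\ell$. Since $\tau$ divides $q^{2\ell}-1$, we see that $\gcd(m,\tau)$ divides $q^2-1$. Thus $x^m$ is trivial on $Z$ and has order at least $\tau^{0.95}/q^2$ on $R$.

For the first block, Lemma~\ref{singer} shows that $x^m$ is a stingray element of dimension $e\leq2\exp(\sqrt{\log n})$. For the second, $x^m$ has order at least $q^{0.9k}$ in a split torus of prime dimension $k\geq\exp(3\sqrt{\log n})\geq400e^2$.
\end{proof}

\begin{lem}\label{primitive}
For uniformly random $x\in G$, with probability $1-o(1)$ every irreducible subgroup of $G$ containing $x$ is quasiprimitive.
\end{lem}

\begin{proof}
Fix a large constant $r_0$. By Lemma~\ref{moments} and Chebyshev's inequality, $x$ has a good split block of dimension at least $n/r_0$, except with probability $O(1/\log r_0)+o(1)$. Suppose it does, and let $\lambda$ be an eigenvalue on this block.

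Let $H\ni x$ be irreducible but not quasiprimitive. By Clifford's theorem, $H$ transitively permutes the homogeneous components $Y_1,\dots,Y_r$ of some normal subgroup, with $r\geq2$. On the sum of a $j$-cycle of components under $x$, all eigenvalues of $x^j$ have multiplicity at least $j$. So $\lambda$ occurs in a component fixed by $x$, say $Y_1$. Hence $\dim Y_1\geq n/r_0$, that is, $r\leq r_0$.

If there is a form, then $Y_1$ is orthogonal to all components but its dual. Either $Y_1$ is nondegenerate, or it is totally isotropic and its dual $Y_2$ is also fixed by $x$. In the latter case both are totally singular: a nonzero invariant quadratic form on $Y_1$ would be the square of an invariant linear form, and would make $Y_1$ self-dual. In every case, therefore, $x$ fixes a splitting whose smaller summand has dimension $n/r$ or $2n/r$. These splittings form $O(r_0)$ orbits under $I$. The stabilizer $J$ of any splitting has $|I:JG|\leq4$, so they form $O(r_0)$ orbits under $G$. Thus $x$ fixes $O(r_0)$ of them on average.

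Let $X$ be the number of good split blocks with dimension in $[\log^3n,\sqrt n]$, and let $\Lambda\to\infty$ be as in Lemma~\ref{moments}. By that lemma, $X\leq\frac32\Lambda$ with probability $1-o(1)$. By the same lemma with $\gamma=2$, the conditional probability that $X\leq\frac32\Lambda$, given that $x$ fixes a particular one of our splittings, is $o(1)$. Summing over the splittings, the probability that $x$ fixes any of them is $o(1)$.

So the probability that the conclusion fails is $O(1/\log r_0)+o(1)$. Since $r_0$ is arbitrary, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{one}]
Let $x$ satisfy the conclusions of Lemmas~\ref{powers} and~\ref{primitive}, and let $H\leq G$ contain $x$ and have no fixed point on $\X$. Then $H$ is irreducible, since a minimal proper nonzero invariant subspace would belong to $\X$. So $H$ is quasiprimitive and Theorem~\ref{jordan} applies. Its second alternative would give a fixed point on $\X$. Hence $H=G$.
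\end{proof}

\section{Two elements}

\begin{proof}[Proof of Theorem~\ref{two}]
If $\langle g,x\rangle\neq G$, then either $x$ is counted by $P_1(G)$, or $g$ and $x$ have a common fixed point in some orbit $\mathcal O$ on $\X$. A given point of $\mathcal O$ is fixed by a random $x$ with probability $1/|\mathcal O|$. So the probability that $\langle g,x\rangle\neq G$ is at most
\[
P_1(G)+\sum_{\mathcal O}\fpr(g,\mathcal O),
\]
and the second assertion follows from Theorem~\ref{one}.

The average of $\fpr(g,\mathcal O)$ over $g\in G$ is $1/|\mathcal O|$. There are $O(n)$ orbits, and by the standard formulas for the numbers of subspaces and quadratic forms of each type, every orbit has at least $q^{n/4}$ points when $n$ is large. Therefore
\[
1-p(G)\leq P_1(G)+O(nq^{-n/4})=o(1).\qedhere
\]
\end{proof}

\end{document}
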